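\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{step}{Step}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Af}{\mathbb{A}_{f}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Alim}{\mathcal{A}}
\newcommand{\Hlim}{\mathcal{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cl}{\mathrm{cl}_{\mathrm{D}}}
\newcommand{\HD}{H_{\mathrm{D}}}
\newcommand{\ee}{\mathbf{e}}
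\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Boundary corrections of special cycles]{Boundary corrections of unitary special cycles in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the special cycles on a unitary modular variety of any signature $(p,q)$
can be extended to a toroidal compactification so that their generating series,
in any genus, is a holomorphic Hermitian modular form with values in cohomology.
This settles the cohomological form of Kudla's conjecture on compactified special cycles for these varieties.
The modularity holds even in Deligne cohomology.
The conjecture in the Chow group remains open for $q>1$,
but it is reduced to the injectivity of the Abel-Jacobi map predicted by Beilinson and Bloch.
\end{abstract}

\maketitle

%%%%Introduction
\section{Introduction}\label{sec: intro}

In \cite{HZ}, Hirzebruch and Zagier showed that
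the modular curves on a compactified Hilbert modular surface,
once corrected by curves in the boundary, are the Fourier coefficients of a modular form.
Kudla and Millson \cite{KM} extended the interior part of this statement
to the cohomology of arithmetic quotients for orthogonal and unitary groups of all signatures.
Kudla (\cite{Ku1} Problem 3) asked for an extension of the boundary part.
His problem was stated as a conjecture for ${\rm O}(n,2)$ and ${\U}(n,1)$
by Bruinier, Rosu and Zemel (\cite{BRZ} Conjecture 1.1),
and for ${\U}(p,q)$ by Greer and Tayou (\cite{GT2} Conjecture 2.4).
It predicts that one can add cycles supported on the boundary of a toroidal compactification
to the closures of the special cycles so that the generating series becomes modular.
Modularity may be asked in cohomology or, more strongly, in the Chow group.

For ${\rm O}(n,2)$ and ${\U}(n,1)$,
divisors were treated in \cite{BHKRY}, \cite{BZ}, \cite{EGT}, \cite{Ga}, and $0$-cycles in \cite{BRZ}.
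Greer and Tayou \cite{GT1} proved the cohomological form for ${\U}(n,1)$
up to the middle codimension, with explicit corrections.
In this paper we prove the cohomological form for ${\U}(p,q)$,
with no restriction on the signature, the genus or the compactification.
We also control the Abel-Jacobi invariants of the corrected cycles.

Our setting is as follows (see \S \ref{sec: unitary} for the details).
\begin{itemize}
\item $V$ is a Hermitian space of signature $(p,q)$ with $p,q\geq 1$ over an imaginary quadratic field,
and $Y={\G}\backslash{\D}$ is the modular variety of dimension $pq$
attached to a neat congruence subgroup ${\G}<{\U}(V)$.
\item $X$ is a smooth projective variety containing $Y$ as a dense open set,
for example a smooth projective toroidal compactification.
\item $g\geq 1$ is an integer, and $Z(T,\varphi)\in {\CH}^{gq}(Y)_{\C}$ is the special cycle
attached to a Hermitian $g\times g$ matrix $T\geq 0$ and a ${\G}$-invariant Schwartz function $\varphi$ on $V({\Af})^{g}$.
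\end{itemize}
Varieties and cycles are defined over ${\Qbar}\subset{\C}$, Chow groups have rational coefficients,
and cohomology is that of the complex points.
We write
\begin{equation*}
{\cl}\colon {\CH}^{c}(X)\to {\HD}^{2c}(X,{\Q}(c))
\end{equation*}
for the cycle map to Deligne cohomology.
A cycle is in its kernel when both its cohomology class and its Abel-Jacobi invariant vanish rationally.

We can now state the main theorem.

\begin{theorem}\label{main}
There are classes $\widetilde{Z}(T,\varphi)\in{\CH}^{gq}(X)_{\C}$,
linear in $\varphi$ and rational when $\varphi$ is ${\Q}$-valued, with the following properties.
\begin{enumerate}
\item The restriction of $\widetilde{Z}(T,\varphi)$ to $Y$ is equal to $Z(T,\varphi)$ in ${\CH}^{gq}(Y)_{\C}$.
\item The series
\begin{equation*}
\sum_{T\geq 0}{\cl}(\widetilde{Z}(T,\varphi))\, e^{2\pi i\, {\rm tr}(T\tau)}
\end{equation*}
is a holomorphic Hermitian modular form of genus $g$ and weight $p+q$
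with values in ${\HD}^{2gq}(X,{\Q}(gq))\otimes_{\Q}{\C}$.
As a function of $\varphi$ it transforms by the Weil representation (Definition \ref{def: modular}).
\end{enumerate}
\end{theorem}

Neatness is assumed only for convenience (Remark \ref{rmk: non-neat}).
Passing to singular cohomology, we obtain the cohomological form of the conjecture.
Let $\varphi$ be ${\Q}$-valued and $\overline{Z}(T,\varphi)\in{\CH}^{gq}(X)$ be any extension of $Z(T,\varphi)$,
such as the Zariski closure when $T>0$.

\begin{corollary}\label{cor: Betti}
There are finitely many cycles $B_{1},\dots,B_{k}$ of codimension $gq$ on $X$, supported on $X-Y$,
and rational numbers $a_{i}(T,\varphi)$ such that
\begin{equation*}
\sum_{T\geq 0}\Big[\, \overline{Z}(T,\varphi)+\sum_{i}a_{i}(T,\varphi)B_{i}\, \Big]\, e^{2\pi i\, {\rm tr}(T\tau)}
\end{equation*}
is a holomorphic Hermitian modular form of genus $g$ and weight $p+q$ with values in $H^{2gq}(X,{\C})$.
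\end{corollary}

We do not prove the conjecture in the Chow group unconditionally.
However, Beilinson and Bloch predict that ${\cl}$ is injective for all smooth projective varieties over ${\Qbar}$
(see \cite{Be} \S 5), and Theorem \ref{main} shows that this is the only missing ingredient.

\begin{corollary}\label{cor: Chow}
Suppose that ${\cl}$ is injective on ${\CH}^{gq}(X)$ for the given variety $X$.
Then the generating series of $\widetilde{Z}(T,\varphi)$ is modular in ${\CH}^{gq}(X)_{\C}$,
and that of $Z(T,\varphi)$ is modular in ${\CH}^{gq}(Y)_{\C}$.
\end{corollary}

The substance of these results lies in the case $q>1$.
When $q=1$, modularity in the Chow group of $Y$ has been established by Raum \cite{Ra},
and then any linear section of ${\CH}^{g}(X)\to{\CH}^{g}(Y)$ produces modular extensions.
When $q>1$ the special cycles are not built from divisors,
and modularity in the Chow group of $Y$ is an open problem (\cite{GT2} \S 2.2).
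The Kudla-Millson theorem only tells us that
certain linear combinations of the closures $\overline{Z}(T,\varphi)$ have cohomology classes which vanish on $Y$.
We have to show that these are the classes of \textit{algebraic cycles on the boundary}.
For a general variety, a statement of this kind is an unproved consequence of the Hodge conjecture (see \cite{Vo}).

We first solve this problem, together with its Abel-Jacobi refinement,
for arbitrary cycles of small codimension.

\begin{theorem}\label{thm: small}
Assume that $q$ is even and $2c<p$.
Every element of ${\CH}^{c}(Y)$ whose class in $H^{2c}(Y,{\Q})$ vanishes
is the restriction of an element $\beta\in{\CH}^{c}(X)$ with ${\cl}(\beta)=0$.
\end{theorem}

The main input here is a theorem of Wildeshaus \cite{Wi}, by which
the intersection cohomology of the Baily-Borel compactification is cut out by an algebraic correspondence.
In small degree this cohomology injects into that of $Y$,
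and for even $q$ it has no odd part by the classification of Vogan and Zuckerman \cite{VZ}.

To deduce Theorem \ref{main}, we enlarge $V$ to a space $V\oplus W$ to which Theorem \ref{thm: small} applies,
restrict the resulting modular form to $Y$, and divide by a theta series of $W$.
With $W$ positive-definite, this is the embedding trick
of Yuan, Zhang and Zhang \cite{YZZ} (see also \cite{HM}).
Kudla \cite{Ku2} and Maeda \cite{Mae1}, \cite{Mae2} used the vanishing of odd cohomology
to derive modularity in the Chow group from the Beilinson-Bloch conjecture
for certain quotients of products of type IV domains or of balls,
and Madapusi \cite{Mad} has set up the embedding trick for general special cycles.
We follow their strategy, with two additions.
One is the treatment of the boundary just described.
The other concerns odd $q$, whose parity no definite $W$ can change.
In that case we take $W$ of signature $(l,1)$,
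and obtain a substitute for the theta series by integrating over a complete subvariety of the ball quotient of $W$.

The plan of the paper is the following.
In \S \ref{sec: unitary} we recall special cycles and prove a product formula for them.
In \S \ref{sec: small} we prove Theorem \ref{thm: small}.
In \S \ref{sec: correction} we prove Theorem \ref{main} and its corollaries.

%%%%Unitary
\section{Unitary modular varieties}\label{sec: unitary}

We fix an imaginary quadratic field $K\subset{\C}$ and the genus $g\geq 1$.
In this section $V$ is a nondegenerate Hermitian space over $K$ of any signature $(p,q)$,
the definite cases being allowed.
Hermitian forms are linear in the second variable.

\subsection{Unitary modular varieties}\label{ssec: recall}

Let ${\D}={\D}_{V}$ be the open set of the Grassmannian consisting of
negative-definite subspaces $z$ of $V_{\C}=V\otimes_{K}{\C}$ of dimension $q$.
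It is a Hermitian symmetric domain of dimension $pq$, reduced to a point when $V$ is definite.
A neat congruence subgroup ${\G}<{\U}(V)$ is contained in ${\rm SU}(V)$ and acts freely on ${\D}$.
The quotient $Y=Y_{\G}={\G}\backslash{\D}$ is a smooth quasi-projective variety.
The boundary strata of its Baily-Borel compactification $Y^{bb}$ are
quotients of the domains of signature $(p-i,q-i)$ with $i\geq 1$ (\cite{BB}).
Therefore
\begin{equation}\label{eqn: codim}
{\rm codim}(Y^{bb}-Y)\geq p+q-1.
\end{equation}

The dual of the tautological subbundle on ${\D}$ descends to a vector bundle ${\E}={\E}_{V}$ of rank $q$ on $Y$.
We put $\xi_{V}=c_{q}({\E})\in{\CH}^{q}(Y)$. Thus $\xi_{V}=1$ when $q=0$.

By the theory of canonical models (\cite{Mi}, \cite{Pi}),
the varieties $Y$ and their Baily-Borel and toroidal compactifications are defined over ${\Qbar}$.
So are the morphisms induced by inclusions of unitary groups,
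the automorphic vector bundles,
and the maps between such bundles that come from equivariant maps over ${\Qbar}$ on the Grassmannians.

\subsection{Special cycles}\label{ssec: special}

For $x=(x_{1},\dots,x_{g})\in V^{g}$, let $T(x)=((x_{i},x_{j}))$ be the Gram matrix
and $r(x)$ be the dimension of the span $\langle x\rangle\subset V$.
The linear forms $(x_{i},\cdot)$ define a section $s_{x}$ of ${\E}^{\oplus g}$ over ${\D}$.
Its zero scheme ${\D}_{x}$ is nonempty if and only if $\langle x\rangle$ is positive-definite (possibly zero).
In that case ${\D}_{x}$ is the domain of $\langle x\rangle^{\perp}$,
and is reduced and smooth of codimension $r(x)q$.
If ${\G}_{x}$ is the stabilizer of $x$ in ${\G}$, we have a finite unramified morphism
\begin{equation*}
f_{x}\colon Y_{x}={\G}_{x}\backslash{\D}_{x}\to Y.
\end{equation*}
Since $T_{z}{\D}={\rm Hom}(z,V_{\C}/z)$, the normal bundle of $f_{x}$ is
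\begin{equation}\label{eqn: normal}
N_{x}\simeq (f_{x}^{\ast}{\E})^{\oplus r(x)}.
\end{equation}
We set
\begin{equation*}
Z(x)=(f_{x})_{\ast}[Y_{x}]\cdot\xi_{V}^{\, g-r(x)}\; \in{\CH}^{gq}(Y),
\end{equation*}
and $Z(x)=0$ if ${\D}_{x}$ is empty.

Let ${\Sch}(V)$ be the space of locally constant, compactly supported functions $V({\Af})^{g}\to{\C}$.
For $\varphi\in{\Sch}(V)^{\G}$ and a Hermitian $g\times g$ matrix $T$ over $K$,
the special cycle is defined by
\begin{equation*}
Z(T,\varphi)=\sum_{x\in{\G}\backslash V^{g},\; T(x)=T}\varphi(x)Z(x)\; \in{\CH}^{gq}(Y)_{\C}.
\end{equation*}
By reduction theory only finitely many terms are nonzero.
The sum vanishes unless $T$ is positive semidefinite and lies in a lattice depending on $\varphi$.

By a \textit{formal series} we mean an expression $\sum_{T}a(T){\ee}(T\tau)$,
where $T$ runs over the positive semidefinite elements of some lattice of Hermitian matrices over $K$,
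and ${\ee}(T\tau)$ stands for $e^{2\pi i\,{\rm tr}(T\tau)}$.
Only finitely many such $T$ have trace below a given bound.
Hence formal series can be multiplied,
and a scalar formal series with nonzero constant term is invertible.
The generating series of special cycles is the formal series
\begin{equation*}
\Theta_{V}(\varphi)=\sum_{T\geq 0}Z(T,\varphi){\ee}(T\tau).
\end{equation*}

Let $W$ be a second Hermitian space and $V'=V\oplus W$ be the orthogonal sum.
Let ${\G}$, $\Delta$, ${\G}'$ be neat congruence subgroups of ${\U}(V)$, ${\U}(W)$, ${\U}(V')$
with ${\G}\times\Delta\subset{\G}'$.
The map $(z,z_{1})\mapsto z\oplus z_{1}$ induces a morphism
\begin{equation*}
\iota\colon Y_{\G}\times Y_{\Delta}\to Y_{{\G}'}.
\end{equation*}
Formulas of the following type are familiar (cf.~\cite{YZZ}, \cite{Ku2}, \cite{Mad}).
We include a proof of the version that we need.

\begin{proposition}\label{prop: product}
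Let $\varphi\in{\Sch}(V)^{\G}$ and $\psi\in{\Sch}(W)^{\Delta}$,
and assume that $\varphi\otimes\psi$ is ${\G}'$-invariant.
Then, in the Chow group of $Y_{\G}\times Y_{\Delta}$, we have
\begin{equation*}
\iota^{\ast}\Theta_{V'}(\varphi\otimes\psi)=\Theta_{V}(\varphi)\times\Theta_{W}(\psi).
\end{equation*}
\end{proposition}

\begin{proof}
We write elements of $(V')^{g}$ as $(x,w)$ with $x\in V^{g}$ and $w\in W^{g}$.
Since $T(x,w)=T(x)+T(w)$, it is enough to show that for each $y\in(V')^{g}$,
\begin{equation}\label{eqn: product}
\iota^{\ast}Z(y)=\sum_{(x,w)\in({\G}\times\Delta)\backslash{\G}'y}Z(x)\times Z(w).
\end{equation}
We have $\iota^{\ast}{\E}_{V'}={\E}_{V}\oplus{\E}_{W}$,
where pullbacks from the two factors are omitted from the notation.
The section $s_{(x,w)}$ restricts to $(s_{x},s_{w})$.
Hence the scheme-theoretic inverse image of ${\D}_{(x,w)}$ in ${\D}_{V}\times{\D}_{W}$ is ${\D}_{x}\times{\D}_{w}$.
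In particular, both sides of \eqref{eqn: product} vanish if ${\D}_{y}$ is empty.

Suppose that ${\D}_{y}$ is nonempty.
The variety $Y_{y}$ is the quotient by ${\G}'$ of the disjoint union of the domains ${\D}_{y'}$ for $y'\in{\G}'y$.
It follows that the fiber product of $\iota$ and $f_{y}$ is the smooth scheme
\begin{equation*}
\bigsqcup_{(x,w)}Y_{x}\times Y_{w},
\end{equation*}
where $(x,w)$ runs over those elements of $({\G}\times\Delta)\backslash{\G}'y$
for which ${\D}_{x}\times{\D}_{w}$ is nonempty.
We apply the excess intersection formula (\cite{Fu} \S 6.3).
By \eqref{eqn: normal}, the excess bundle on $Y_{x}\times Y_{w}$ has class
\begin{equation*}
[N_{y}]-[N_{x}]-[N_{w}]=(r(y)-r(x))[{\E}_{V}]+(r(y)-r(w))[{\E}_{W}]
\end{equation*}
in the Grothendieck group.
Both coefficients are nonnegative, because $\langle (x,w)\rangle$ projects onto $\langle x\rangle$ and onto $\langle w\rangle$.
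So its top Chern class is $\xi_{V}^{\,r(y)-r(x)}\xi_{W}^{\,r(y)-r(w)}$.
After multiplication by $\iota^{\ast}\xi_{V'}^{\,g-r(y)}=(\xi_{V}\xi_{W})^{g-r(y)}$,
the contribution of this component is $Z(x)\times Z(w)$.
This proves \eqref{eqn: product}.
\end{proof}

The case $W=0$ says that $\Theta_{V}(\varphi)$ is compatible with pullback to smaller groups ${\G}$.

\subsection{Modularity}\label{ssec: modularity}

The quasi-split unitary group ${\U}(g,g)$ over ${\Q}$ attached to $K$ acts on the Hermitian upper half space
\begin{equation*}
{\HH}_{g}=\{\, \tau\in M_{g}({\C}) \: | \: {\rm Im}\,\tau=(\tau-\tau^{\ast})/2i>0 \,\}.
\end{equation*}
For $\gamma=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)$ we put $j(\gamma,\tau)=\det(C\tau+D)$.
We fix a unitary Hecke character $\chi$ of $K$ which restricts to the quadratic character of $K/{\Q}$
and has $\chi_{\infty}(a)=\bar{a}/|a|$.
Let $\omega_{V}$ be the Weil representation of ${\U}(g,g)({\Af})$ on ${\Sch}(V)$
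defined by the standard additive character and the splitting character $\chi^{\dim V}$ (see \cite{HKS}).
It commutes with the action of ${\U}(V)$, and with this normalization we have
\begin{equation}\label{eqn: Weil}
\omega_{V\oplus W}=\omega_{V}\otimes\omega_{W}.
\end{equation}

\begin{definition}\label{def: modular}
Let $\varphi\mapsto f(\varphi)$ be a linear map from ${\Sch}(V)$, or from ${\Sch}(V)^{\G}$,
to scalar formal series.
We call $f$ \textit{modular} if each $f(\varphi)$ converges absolutely and locally uniformly
to a function $f(\tau,\varphi)$ on ${\HH}_{g}$, and
\begin{equation}\label{eqn: modular}
f(\gamma\tau,\omega_{V}(\gamma)\varphi)=j(\gamma,\tau)^{\dim V}f(\tau,\varphi)
\qquad \textrm{for all}\;\; \gamma\in{\U}(g,g)({\Q}).
\end{equation}
When the coefficients of $f$ lie in a ${\C}$-linear space $M$,
we call $f$ modular if $\ell\circ f$ is modular for every linear form $\ell\colon M\to{\C}$.
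\end{definition}

Each $\varphi$ is fixed by a congruence subgroup of ${\U}(g,g)({\Q})$.
If $f$ is modular, all series $\ell\circ f(\varphi)$ are Hermitian modular forms of weight $\dim V$ for this subgroup,
holomorphic at every cusp by \eqref{eqn: modular}.
Such forms span a finite-dimensional space,
so $f(\varphi)$ is a finite sum of scalar modular forms multiplied by vectors of $M$.
For an integral lattice $L$, the functions on $(L^{\vee}/L)^{g}$ give the usual vector-valued formulation.
Modularity is preserved by linear maps $M\to M'$.
Since linear forms extend from subspaces, it can also be tested after an injective linear map.

We put ${\Hlim}^{i}(V)=\varinjlim_{\G}H^{i}(Y_{\G},{\C})$,
where the limit is taken over the neat congruence subgroups.

\begin{theorem}[Kudla-Millson \cite{KM} Theorem 2]\label{thm: KM}
Let $g\leq p$.
The series $\Theta_{V}$ is modular with values in ${\Hlim}^{2gq}(V)$.
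\end{theorem}

Indeed, a linear form on $H^{2gq}(Y_{\G},{\C})$ is given by a closed form of compact support.
Kudla and Millson identify the resulting scalar series with
the integral of this form against their theta kernel with finite part $\varphi$,
and \eqref{eqn: modular} is the automorphy of that kernel.
When $q=0$, the statement is the classical transformation law of theta series.

%%%%Small codimension
\section{Cycles of small codimension}\label{sec: small}

In \S \ref{ssec: AJ} we introduce the quotient of the Chow group of $Y$ in which we will work.
In \S \ref{ssec: IM} we recall the theorem of Wildeshaus,
and in \S \ref{ssec: proof small} we derive Theorem \ref{thm: small} from it.

\subsection{Abel-Jacobi equivalence on open varieties}\label{ssec: AJ}

In this subsection $Y$ is any smooth quasi-projective variety of pure dimension,
and $X$ is a smooth projective compactification of $Y$.
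Let ${\CH}^{c}(X)_{AJ}$ be the kernel of ${\cl}$, and $N^{c}(Y)$ be its image in ${\CH}^{c}(Y)$.
We define
\begin{equation*}
A^{c}(Y)={\CH}^{c}(Y)/N^{c}(Y).
\end{equation*}
The cycle map to $H^{2c}(Y,{\Q})$ factors through $A^{c}(Y)$.

\begin{lemma}\label{lem: functorial}
The group $A^{c}(Y)$ does not depend on $X$.
Pullback by any morphism $f\colon Y_{1}\to Y$ descends to these groups,
and so does pushforward when $f$ is proper.
If $f$ is finite \'etale and surjective, then $f^{\ast}\colon A^{c}(Y)\to A^{c}(Y_{1})$ is injective.
\end{lemma}

\begin{proof}
Let $X_{1}$ be a smooth projective compactification of $Y_{1}$ on which
$f$ extends to a morphism $\bar{f}\colon X_{1}\to X$.
By resolution of singularities it exists, and may be chosen to dominate any given compactification.
The map ${\cl}$ commutes with $\bar{f}^{\ast}$ and $\bar{f}_{\ast}$, so these preserve its kernel.
We have $(\bar{f}^{\ast}\alpha)|_{Y_{1}}=f^{\ast}(\alpha|_{Y})$.
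If $f$ is proper, then $\bar{f}^{-1}(Y)=Y_{1}$, and hence also
$(\bar{f}_{\ast}\beta)|_{Y}=f_{\ast}(\beta|_{Y_{1}})$.
For $f={\rm id}$, these two identities show that $X_{1}$ and $X$ define the same subgroup $N^{c}(Y)$.
Any two compactifications are dominated by a third, so the first assertion follows.
For general $f$ the identities give the second assertion.
The last one holds because $f_{\ast}f^{\ast}$ is multiplication by the degree.
\end{proof}

Returning to unitary modular varieties, we put
\begin{equation*}
{\Alim}^{c}(V)=\varinjlim_{\G}A^{c}(Y_{\G})_{\C}.
\end{equation*}
Each $A^{c}(Y_{\G})_{\C}$ injects into ${\Alim}^{c}(V)$ by Lemma \ref{lem: functorial}.
For every $\varphi\in{\Sch}(V)$ we may regard $\Theta_{V}(\varphi)$
as a formal series with coefficients in ${\Alim}^{gq}(V)$.

\subsection{The intersection motive}\label{ssec: IM}

Let $M$ be a pure Shimura variety of neat level over its reflex field.
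Assume that the connected center of the group is isogenous to
the product of a ${\Q}$-split torus and a torus of compact type.
Let $j\colon M\hookrightarrow M^{bb}$ be the Baily-Borel compactification
and $i$ be the inclusion of its boundary.
We use Chow motives with rational coefficients over a base, in the sense of \cite{Wi}.
They form a subcategory of the category of Beilinson motives \cite{CD},
and include the direct image of the unit motive ${\one}$ under any proper morphism with regular source.

\begin{theorem}[Wildeshaus \cite{Wi} Theorems 0.1, 0.2 and Corollary 0.3]\label{thm: Wildeshaus}
There is a Chow motive $j_{!\ast}{\one}$ over $M^{bb}$ extending ${\one}_{M}$ with the following properties.
\begin{enumerate}
\item Every Chow motive over $M^{bb}$ extending ${\one}_{M}$ is isomorphic to
$j_{!\ast}{\one}\oplus i_{\ast}P$ for a Chow motive $P$ over the boundary.
\item The Betti realization of $j_{!\ast}{\one}$ is the intersection complex of $M^{bb}$,
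shifted so as to restrict to the constant sheaf ${\Q}$ on $M$.
\end{enumerate}
\end{theorem}

We translate this into a statement on correspondences.

\begin{corollary}\label{cor: projector}
Let ${\G}<{\U}(V)$ be the principal congruence subgroup of level $\geq 3$ of a lattice in $V$, and $Y=Y_{\G}$.
There are a smooth projective compactification $X_{0}$ of $Y$ and
an idempotent correspondence $e\in{\CH}^{pq}(X_{0}\times X_{0})$ such that
\begin{enumerate}
\item $(e\alpha)|_{Y}=\alpha|_{Y}$ in ${\CH}^{c}(Y)$ for every $\alpha\in{\CH}^{c}(X_{0})$;
\item $eH^{k}(X_{0},{\Q})\simeq IH^{k}(Y^{bb},{\Q})$ for every $k$,
compatibly with the restriction maps to $H^{k}(Y,{\Q})$.
\end{enumerate}
\end{corollary}

\begin{proof}
The variety $Y$ is a geometric connected component of a Shimura variety $M$ of neat level for ${\rm GU}(V)$.
The center ${\rm Res}_{K/{\Q}}\mathbb{G}_{m}$ satisfies the above assumption.
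Let $\pi\colon\tilde{M}\to M^{bb}$ be a projective resolution which is an isomorphism over $M$.
Then $\pi_{\ast}{\one}$ is a Chow motive extending ${\one}_{M}$,
so $\pi_{\ast}{\one}\simeq j_{!\ast}{\one}\oplus i_{\ast}P$.
Let $e$ be the projector onto the first summand.
Since $j^{\ast}i_{\ast}=0$, we have $j^{\ast}e={\rm id}$.

We extend scalars to ${\Qbar}$, restrict to the component $Y^{bb}$, and put $X_{0}=\pi^{-1}(Y^{bb})$.
The direct image of $e$ on ${\rm Spec}\,{\Qbar}$ is an idempotent endomorphism of the Chow motive of $X_{0}$,
that is, an idempotent correspondence.
It acts by composition with $e$ on
\begin{equation*}
{\CH}^{c}(X_{0})={\rm Hom}({\one}_{Y^{bb}},\, \pi_{\ast}{\one}(c)[2c]).
\end{equation*}
In these terms restriction to $Y$ is the functor $j^{\ast}$, which gives (1).
The Betti realization commutes with direct images and with $j^{\ast}$,
so (2) follows from Theorem \ref{thm: Wildeshaus} (2).
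\end{proof}

\subsection{Proof of Theorem \ref{thm: small}}\label{ssec: proof small}

Let $q\geq 2$ be even and $2c<p$.
The theorem asserts that
\begin{equation}\label{eqn: injective}
A^{c}(Y)\to H^{2c}(Y,{\Q})
\end{equation}
is injective.
By Lemma \ref{lem: functorial} we are free to shrink ${\G}$ and to change the compactification.
Thus we may place ourselves in the situation of Corollary \ref{cor: projector}.

Let $z\in{\CH}^{c}(Y)$ have trivial cohomology class.
We extend it to $\alpha\in{\CH}^{c}(X_{0})$ and put $\beta=e\alpha$.
Then $\beta|_{Y}=z$ and $e\beta=\beta$.
The cohomology class of $\beta$ belongs to $IH^{2c}(Y^{bb},{\Q})$ and restricts to zero on $Y$.
By the cosupport condition for the intersection complex,
the map $IH^{k}(Y^{bb},{\Q})\to H^{k}(Y,{\Q})$ is an isomorphism for $k<{\rm codim}(Y^{bb}-Y)$.
By \eqref{eqn: codim} this applies to $k=2c$.
Hence $\beta$ is homologically trivial, and ${\cl}(\beta)$ lies in the rational intermediate Jacobian
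\begin{equation*}
J=H^{2c-1}(X_{0},{\C})\, /\, (F^{c}+H^{2c-1}(X_{0},{\Q}(c))).
\end{equation*}
By Proposition \ref{prop: odd} below, $eH^{2c-1}(X_{0},{\Q})=0$, so $e$ acts on $J$ as zero.
Therefore ${\cl}(\beta)=e\,{\cl}(\beta)=0$.
This shows that $z\in N^{c}(Y)$, as required.
\qed

\vspace{0.3cm}

It remains to justify the vanishing used at the end of the proof.

\begin{proposition}\label{prop: odd}
If $q\geq 2$ is even, then $IH^{k}(Y^{bb},{\Q})=0$ for all odd $k<p$.
\end{proposition}

\begin{proof}
Let $G={\rm SU}(p,q)$, let $K_{\infty}$ be its standard maximal compact subgroup,
and let $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$ be the complexified Cartan decomposition.
By Zucker's conjecture, proved in \cite{Lo} and \cite{SS},
$IH^{k}(Y^{bb},{\C})$ is the $L^{2}$-cohomology of $Y$.
By \cite{BC}, this is a finite direct sum of spaces $H^{k}(\mathfrak{g},K_{\infty};\pi)$
with $\pi$ an irreducible unitary representation of $G$.

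By \cite{VZ}, a representation $\pi$ which contributes is of the form $A_{\mathfrak{q}}$.
Here $\mathfrak{q}=\mathfrak{l}\oplus\mathfrak{u}$ is the sum of the zero and the positive eigenspaces
for the adjoint action of a real diagonal matrix ${\rm diag}(a_{1},\dots,a_{p},b_{1},\dots,b_{q})$.
Moreover,
\begin{equation*}
H^{k}(\mathfrak{g},K_{\infty};A_{\mathfrak{q}})\simeq
{\rm Hom}_{\mathfrak{l}\cap\mathfrak{k}}(\wedge^{k-R}(\mathfrak{l}\cap\mathfrak{p}),{\C}),
\end{equation*}
where
\begin{equation*}
R=\dim(\mathfrak{u}\cap\mathfrak{p})=\#\{\,(i,j) \: | \: a_{i}\ne b_{j}\,\}.
\end{equation*}
Suppose that this space is nonzero for some $k<p$.
The center of $\mathfrak{k}$ is contained in $\mathfrak{l}\cap\mathfrak{k}$ and
acts on $\mathfrak{p}^{+}$ and $\mathfrak{p}^{-}$ by opposite nonzero weights.
Hence $k-R$ is even and nonnegative.
If the $b_{j}$ were not all equal, each index $i$ would contribute to $R$, and we would have $k\geq R\geq p$.
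So the $b_{j}$ are all equal, and $R$ is a multiple of $q$.
It follows that $k$ is even.
\end{proof}

%%%%Boundary corrections
\section{Boundary corrections}\label{sec: correction}

In this section $V$ has arbitrary signature $(p,q)$ with $p,q\geq 1$.
We prove Theorem \ref{main} in \S \ref{ssec: proof main} and its corollaries in \S \ref{ssec: proof cor}.

\subsection{Proof of Theorem \ref{main}}\label{ssec: proof main}

Let $\epsilon\in\{0,1\}$ be congruent to $q$ modulo $2$.
We choose a Hermitian space $W$ over $K$ of signature $(l,\epsilon)$ with $l>2g(q+1)$, and put
\begin{equation*}
V'=V\oplus W, \qquad c=gq, \qquad c'=g(q+\epsilon).
\end{equation*}
We start from the large space $V'$.

\begin{step}\label{step1}
The series $\Theta_{V'}$ is modular with values in ${\Alim}^{c'}(V')$.
\end{step}

\begin{proof}
The signature of $V'$ is $(p+l,q+\epsilon)$, where $q+\epsilon$ is even and $2c'<p+l$.
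By Theorem \ref{thm: small}, in the form \eqref{eqn: injective},
the map ${\Alim}^{c'}(V')\to{\Hlim}^{2c'}(V')$ is injective.
So the claim follows from Theorem \ref{thm: KM}.
\end{proof}

Next we attach a scalar series to $W$.
We fix a neat congruence subgroup $\Delta_{0}<{\U}(W)$ and
a smooth \textit{projective} subvariety $S\subset Y_{\Delta_{0}}$ of dimension $g\epsilon$ such that
\begin{equation}\label{eqn: a0}
a_{0}:=\deg(\xi_{W}^{\,g}|_{S})\ne 0.
\end{equation}
If $\epsilon=0$, then $\Delta_{0}$ is trivial and we let $S$ be the point $Y_{\Delta_{0}}$.
If $\epsilon=1$, then $Y_{\Delta_{0}}$ is a ball quotient of dimension $l>g$.
Its Baily-Borel compactification adds finitely many points,
and is embedded in a projective space by sections of a power of ${\E}_{W}^{-1}$.
A general linear section of dimension $g$ is smooth, misses the cusps and satisfies \eqref{eqn: a0}.
We take it as $S$.

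For a congruence subgroup $\Delta\subset\Delta_{0}$,
let $S_{\Delta}\subset Y_{\Delta}$ be the inverse image of $S$.
It is an \'etale cover of $S$ of degree $[\Delta_{0}:\Delta]$.
The maps
\begin{equation*}
H^{2g\epsilon}(Y_{\Delta},{\C})\to{\C}, \qquad
\eta\mapsto\frac{1}{[\Delta_{0}:\Delta]}\int_{S_{\Delta}}\eta,
\end{equation*}
therefore define a linear form on ${\Hlim}^{2g\epsilon}(W)$.
For $\psi\in{\Sch}(W)$, let $\theta(\psi)$ be the image of $\Theta_{W}(\psi)$ under this linear form.
By Theorem \ref{thm: KM}, $\theta$ is modular.
For a lattice $\Lambda\subset W$ we denote by $\psi_{\Lambda}$
the characteristic function of the closure of $\Lambda^{g}$ in $W({\Af})^{g}$.

\begin{step}\label{step2}
The series $\theta(\psi_{\Lambda})$ has constant term $a_{0}$,
and the functions $\theta(\tau,\psi)$ for $\psi\in{\Sch}(W)$ have no common zero on ${\HH}_{g}$.
\end{step}

\begin{proof}
If $T(w)=0$ and ${\D}_{w}$ is nonempty, then $w=0$.
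Hence $Z(0,\psi_{\Lambda})=\xi_{W}^{\,g}$, which gives the first claim.
For an integer $n>0$ we have $Z(nw)=Z(w)$ and $T(nw)=n^{2}T(w)$, so
\begin{equation*}
\theta(\tau,\psi_{n\Lambda})=\theta(n^{2}\tau,\psi_{\Lambda}).
\end{equation*}
For fixed $\tau$, the right side tends to $a_{0}\ne 0$ as $n\to\infty$, by dominated convergence.
\end{proof}

\begin{step}\label{step3}
There is a linear map $\rho\colon{\Alim}^{c'}(V')\to{\Alim}^{c}(V)$ such that
\begin{equation*}
\rho(\Theta_{V'}(\varphi\otimes\psi))=\Theta_{V}(\varphi)\cdot\theta(\psi)
\end{equation*}
as formal series, for all $\varphi\in{\Sch}(V)$ and $\psi\in{\Sch}(W)$.
\end{step}

\begin{proof}
Let $\alpha\in A^{c'}(Y_{{\G}'})$.
We choose neat congruence subgroups ${\G}<{\U}(V)$ and $\Delta\subset\Delta_{0}$ with ${\G}\times\Delta\subset{\G}'$,
and consider the morphisms
\begin{equation*}
Y_{\G}\stackrel{{\rm pr}}{\longleftarrow}Y_{\G}\times S_{\Delta}\stackrel{\iota}{\longrightarrow}Y_{{\G}'}.
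\end{equation*}
The projection ${\rm pr}$ is smooth and proper of relative dimension $g\epsilon=c'-c$.
By Lemma \ref{lem: functorial} we can define
\begin{equation*}
\rho(\alpha)=\frac{1}{[\Delta_{0}:\Delta]}\,{\rm pr}_{\ast}\iota^{\ast}\alpha\;\in A^{c}(Y_{\G}).
\end{equation*}
By the projection formula, this does not change when $\Delta$ is shrunk.
By flat base change, it is compatible with shrinking ${\G}$.
It is compatible with shrinking ${\G}'$ by functoriality of pullback.
So $\rho$ is well defined on the direct limit.
The asserted identity is obtained by restricting the formula of Proposition \ref{prop: product}
to $Y_{\G}\times S_{\Delta}$ and applying $[\Delta_{0}:\Delta]^{-1}{\rm pr}_{\ast}$.
\end{proof}

We now divide by $\theta$.

\begin{step}\label{step4}
The series $\Theta_{V}$ is modular with values in ${\Alim}^{c}(V)$.
\end{step}

\begin{proof}
Let $\ell$ be a linear form on ${\Alim}^{c}(V)$.
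We put $f=\ell\circ\Theta_{V}$ and $F=\ell\circ\rho\circ\Theta_{V'}$.
By Step \ref{step1}, $F$ is modular, and by Step \ref{step3} we have the identity of formal series
\begin{equation}\label{eqn: F=f theta}
F(\varphi\otimes\psi)=f(\varphi)\,\theta(\psi).
\end{equation}
It implies that, for any $\psi,\psi'\in{\Sch}(W)$,
\begin{equation*}
F(\varphi\otimes\psi)\,\theta(\psi')=F(\varphi\otimes\psi')\,\theta(\psi).
\end{equation*}
All four series here converge absolutely, so this is also an identity of functions.
In view of Step \ref{step2}, the quotients $F(\tau,\varphi\otimes\psi)/\theta(\tau,\psi)$ glue to
a holomorphic function $h(\tau,\varphi)$ on the whole of ${\HH}_{g}$, which satisfies
\begin{equation}\label{eqn: F=h theta}
F(\tau,\varphi\otimes\psi)=h(\tau,\varphi)\,\theta(\tau,\psi)
\qquad \textrm{for all}\;\; \psi\in{\Sch}(W).
\end{equation}

We claim that $f(\varphi)$ converges to $h(\tau,\varphi)$.
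Take $\psi=\psi_{\Lambda}$ and write $\theta(\psi)=a_{0}+\sum_{T\ne 0}a_{T}{\ee}(T\tau)$.
By \eqref{eqn: F=h theta}, $h(\tau,\varphi)$ is invariant under translation by a lattice of Hermitian matrices.
Hence it has a Fourier expansion converging absolutely and locally uniformly on the tube domain ${\HH}_{g}$.
For $t$ large, we have $\sum_{T\ne 0}|a_{T}{\ee}(T\tau)|<|a_{0}|/2$ on the region ${\rm Im}\,\tau>t\cdot 1_{g}$.
On this region the geometric series shows that
the formal inverse of $\theta(\psi)$ converges absolutely to $1/\theta(\tau,\psi)$.
So the Fourier expansion of $h(\tau,\varphi)$ is the formal product $F(\varphi\otimes\psi)\,\theta(\psi)^{-1}$.
This is $f(\varphi)$ by \eqref{eqn: F=f theta}, and the claim is proved.

Finally, let $\gamma\in{\U}(g,g)({\Q})$.
We write \eqref{eqn: F=h theta} for $\gamma\tau$, $\omega_{V}(\gamma)\varphi$ and $\omega_{W}(\gamma)\psi$.
Using \eqref{eqn: Weil} and the modularity of $F$ and $\theta$, we obtain
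\begin{equation*}
j(\gamma,\tau)^{\dim V'}\,h(\tau,\varphi)\,\theta(\tau,\psi)
=h(\gamma\tau,\omega_{V}(\gamma)\varphi)\; j(\gamma,\tau)^{\dim W}\,\theta(\tau,\psi).
\end{equation*}
For a given $\tau$ we choose $\psi$ with $\theta(\tau,\psi)\ne 0$ and cancel it.
What remains is \eqref{eqn: modular} for $f$.
\end{proof}

We return to the given group ${\G}$ and the given compactification $X$ of $Y=Y_{\G}$.

\begin{step}\label{step5}
There is a ${\Q}$-linear map $s\colon{\CH}^{c}(Y)\to{\CH}^{c}(X)$ such that
the classes $\widetilde{Z}(T,\varphi)=s(Z(T,\varphi))$ have the properties stated in Theorem \ref{main}.
\end{step}

\begin{proof}
The restriction map ${\CH}^{c}(X)\to{\CH}^{c}(Y)$ is surjective,
and it sends ${\CH}^{c}(X)_{AJ}$ onto $N^{c}(Y)$.
We choose a linear section of ${\CH}^{c}(X)_{AJ}\to N^{c}(Y)$,
and extend it to a linear section $s$ of the restriction map.
Then $s(Z(T,\varphi))$ restricts to $Z(T,\varphi)$, is linear in $\varphi$,
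and is rational for ${\Q}$-valued $\varphi$.

By construction, ${\cl}\circ s$ vanishes on $N^{c}(Y)$, so it induces a linear map
\begin{equation*}
A^{c}(Y)_{\C}\to{\HD}^{2c}(X,{\Q}(c))\otimes_{\Q}{\C}.
\end{equation*}
The series in Theorem \ref{main} is the image of $\Theta_{V}(\varphi)$ under this map.
Since $A^{c}(Y)_{\C}$ injects into ${\Alim}^{c}(V)$,
Step \ref{step4} shows that the restriction of $\Theta_{V}$ to ${\Sch}(V)^{\G}$ is modular with values in $A^{c}(Y)_{\C}$.
Hence its image is modular, and Theorem \ref{main} follows.
\end{proof}

\subsection{Proof of the corollaries}\label{ssec: proof cor}

The classes of codimension $gq$ cycles supported on $X-Y$ span a subspace of
the finite-dimensional space $H^{2gq}(X,{\Q})$.
Let $B_{1},\dots,B_{k}$ be such cycles whose classes form a basis of this subspace.
The difference $\widetilde{Z}(T,\varphi)-\overline{Z}(T,\varphi)$ restricts to zero in ${\CH}^{gq}(Y)$.
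By the localization sequence it is represented by a cycle on $X-Y$.
So its cohomology class is $\sum_{i}a_{i}(T,\varphi)[B_{i}]$ with $a_{i}(T,\varphi)\in{\Q}$.
The cycle map to $H^{2gq}(X,{\Q})$ factors through ${\cl}$,
and Corollary \ref{cor: Betti} follows from Theorem \ref{main}.

If ${\cl}$ is injective on ${\CH}^{gq}(X)$, then modularity in ${\CH}^{gq}(X)_{\C}$
can be tested in Deligne cohomology, where it holds by Theorem \ref{main}.
Restricting to $Y$, we get the second assertion of Corollary \ref{cor: Chow}.
\qed

\begin{remark}\label{rmk: non-neat}
Let ${\G}$ be any congruence subgroup, for instance the full unitary group of a lattice.
We take a neat normal congruence subgroup ${\G}_{1}\subset{\G}$ and
a smooth projective compactification $X_{1}$ of $Y_{{\G}_{1}}$ on which $G={\G}/{\G}_{1}$ acts.
Toroidal compactifications with this property exist (\cite{Pi}).
The average over $G$ of the section $s$ of Step \ref{step5} is again a section
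sending $N^{c}(Y_{{\G}_{1}})$ into ${\CH}^{c}(X_{1})_{AJ}$, and it is $G$-equivariant.
With this choice, $\widetilde{Z}(T,\varphi)$ is $G$-invariant for every $\varphi\in{\Sch}(V)^{\G}$.
Thus Theorem \ref{main} and Corollary \ref{cor: Betti} hold for
the smooth orbifold compactification $[X_{1}/G]$ of $[{\G}\backslash{\D}]$.
\end{remark}

\begin{remark}\label{rmk: unique}
The corrections depend on the choice of $s$.
Two choices differ by a modular form whose coefficients are classes of boundary cycles.
In contrast to the case $q=1$ studied in \cite{GT1},
our argument gives no closed formula for the numbers $a_{i}(T,\varphi)$.
\end{remark}

\end{document}
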